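\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\Pmax}{{\mathbb P}_{\rm max}}
\newcommand{\MM}{{\sf MM}}
\newcommand{\PFA}{{\sf PFA}}
\newcommand{\MA}{{\sf MA}_{\omega_1}}
\newcommand{\AD}{{\sf AD}}
\newcommand{\DC}{{\sf DC}}
\newcommand{\ZF}{{\sf ZF}}
\newcommand{\ZFC}{{\sf ZFC}}
\newcommand{\NS}{{\sf NS}_{\omega_1}}
\newcommand{\Col}{{\rm Col}}
\newcommand{\HC}{{\rm HC}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\pf}{\noindent{\sc Proof}}
\newcommand{\done}[1]{\hfill$\square$ (#1)\bigskip}

\title{Martin's Maximum${}^{++}$ and genericity over arbitrary models of determinacy}
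\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that under Martin's Maximum${}^{++}$, the filter witnessing Woodin's axiom $(*)$ is $\Pmax$-generic over every inner model of $\AD_\R+\DC$ which contains the reals. If there is a measurable Woodin cardinal, the same holds for every such model of $\AD^+$, and no two of these models diverge. We also show that the proposed strengthening $\MM^{*,++}$ of Martin's Maximum${}^{++}$ is inconsistent.
\end{abstract}

\section{Introduction.}

Two kinds of maximality principles answer Cantor's Continuum Problem with $2^{\aleph_0}=\aleph_2$. The first are the strong forcing axioms: the Proper Forcing Axiom $\PFA$, Martin's Maximum $\MM$, and its strengthening $\MM^{++}$, see \cite{FMS}. The second arise from forcing with Woodin's partial order $\Pmax$ over a model of the Axiom of Determinacy, see \cite{Wo}. The basic principle of the second kind is $(*)$. It asserts that $L(\R)$ satisfies $\AD$ and that ${\cal P}(\omega_1)$ is contained in a $\Pmax$-generic extension of $L(\R)$. Asper\'o and Schindler connected the two approaches.

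Fix, for the whole paper, a set $A\subset\omega_1$ with $\omega_1^{L[A]}=\omega_1$. Under $\MM$, it determines a filter $g_A\subset\Pmax$, whose definition is recalled in Section \ref{prelim}.

\begin{theorem}\label{AS} {\em\textbf{(Asper\'o-Schindler \cite{AS})}}
Assume $\MM^{++}$. Then $g_A$ is $\Pmax$-generic over $L(\R)$, and it witnesses $(*)$.
\end{theorem}

\subsection{Other models of determinacy.}

By a {\em determinacy model} we mean an inner model of $\ZF+\AD$ containing all reals. As $L(\R)$ is only the least such model, one wants to know over which of the others $g_A$ is generic. By \cite[Theorem 2.12]{AS}, it is generic over $L(\Gamma,\R)$ if $\Gamma={\cal P}(\R)\cap L(\Gamma,\R)$ is {\em productive}. This requires that the sets in $\Gamma$ be universally Baire and that projective statements about them be generically absolute. For $L(\R)$, productivity comes from Steel's core model induction \cite{St}.

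Large cardinals alone do not supply this hypothesis for other models. Two determinacy models {\em diverge} if each has a set of reals which the other lacks. Woodin showed that a Woodin limit of Woodin cardinals yields a forcing extension with divergent models of $\AD^+$, see \cite{Fa2}. In the presence of large cardinals, two such models cannot both consist of universally Baire sets. We show that under $\MM^{++}$ the hypothesis can be dropped.

\begin{theorem}\label{main}
Assume $\MM^{++}$, and let $M$ be a determinacy model.
\begin{enumerate}
\item[(1)] $g_A$ meets every dense subset of $\Pmax$ which is Suslin in $M$. In particular, if $M\models\AD_\R+\DC$, then $g_A$ is $\Pmax$-generic over $M$.
\item[(2)] If $M\models\AD^+$ and there is a measurable Woodin cardinal in $V$, then $g_A$ is $\Pmax$-generic over $M$.
\end{enumerate}
\end{theorem}

Part (1) has no large cardinal hypothesis, and of $\AD$ it uses only that $M$ has no $\omega_1$-sequence of distinct reals. The reason behind Theorem \ref{main} is that forcing axioms turn Suslin representations inside $M$ into generically absolute representations in $V$.

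\begin{theorem}\label{ub}
Let $M$ be a determinacy model.
\begin{enumerate}
\item[(1)] Under $\PFA$, every set of reals which is Suslin and co-Suslin in $M$ is universally Baire.
\item[(2)] Assume $\MM^{++}$ and that there is a measurable Woodin cardinal. If $M\models\AD^+$, then every set of reals in $M$ is universally Baire. Moreover, there are no divergent models of $\AD^+$.
\end{enumerate}
\end{theorem}

We do not know whether the large cardinal can be removed from the second parts of these theorems. Theorem \ref{AS} does remove it for $M=L(\R)$.

\subsection{Larger structures.}

One may also try to strengthen Theorem \ref{AS} by going beyond $H_{\omega_2}$. Schindler's axiom $\MM^{*,++}$, see \cite{Sch}, is a common strengthening of $\MM^{++}$ and $(*)$. It reflects every ``honestly consistent'' $\Sigma_1$ statement about a structure of any size. In \cite[Section 4]{AS} it is asked whether $\MM^{*,++}$ is stronger than $\MM^{++}$, and whether it is consistent. Schindler and Yasuda \cite{SY} obtained a model of its restriction to structures of size $2^{\aleph_0}$. The unrestricted axiom is false.

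\begin{theorem}\label{incon}
$\ZFC$ refutes $\MM^{*,++}$. In fact, $\MM^{*,++}$ fails for a structure whose size is the number of universally Baire sets of reals.
\end{theorem}

\subsection{Earlier work.}

We use the forcing of \cite{AS} unchanged. What is new is the construction of the tree which that forcing takes as its input. Our construction combines almost disjoint coding and reshaping \cite{JS} with the specialization of trees, an idea going back to Harrington and Shelah \cite{HS}. Reshaping was used to extract strength from forcing axioms by Schindler \cite{Sch2}. We pass from $\omega_1$ to larger cardinals by the guessing models of Viale and Wei\ss{} \cite{VW}. The transfer of measures in Section \ref{top} is a standard device of Woodin's, see \cite{St2}.

The results closest to Theorem \ref{ub} assume universal Baireness at $\omega_1$. From it, Zoble \cite{Zo} derives full universal Baireness of self-justifying systems under stationary reflection. Also from it, Woodin \cite{Wo2} derives under $\MM^{++}({\mathfrak c})$ that the Suslin co-Suslin sets of two models of $\AD^+$ are comparable; this is the $\AD^+$ Conjecture. For questions about divergent models under $\MM$, see Trang \cite[Question 5.1]{Tr}.

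We assume familiarity with forcing and with trees on ordinals. Section \ref{top} also uses the stationary tower, as presented in \cite{La}.

\section{Preliminaries.}\label{prelim}

If $X\prec H_\theta$ is countable, then $\bar X$ is its transitive collapse, and $\bar a$ is the image of $a\in X$ under the collapse. Names for reals are nice names. Thus a $\Col(\omega,\lambda)$-name for a real is a subset of $L_\lambda$ when $\lambda$ is a cardinal.

By a {\em structure} we mean some ${\cal M}=(M;\in,(R_i\colon i<\omega_1))$ with $M$ transitive. Let $\varphi$ be $\Sigma_1$ in the language with $\in$ and a predicate for $\NS$. Then $\Psi({\cal M},\varphi)$ says that there is a structure $\bar{\cal M}$ of size $\aleph_1$ such that $\varphi(\bar{\cal M})$ holds and there is an elementary $\pi\colon\bar{\cal M}\to{\cal M}$. By \cite[Theorem 1.3]{CS}, $\MM^{++}$ is equivalent to the statement that $\Psi({\cal M},\varphi)$ holds whenever a stationary set preserving forcing forces $\varphi({\cal M})$. We always put the singletons $\{\xi\}$, $\xi\leq\omega_1$, among the $R_i$, so that $\pi$ fixes each $\xi\leq\omega_1$.

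For $\Pmax$ we follow \cite[Definition 2.2]{AS}. Conditions are coded by reals via their elementary diagrams, as in \cite[Convention 3.2]{AS}. The set of codes is $\Pi^1_2$. There is a $\Sigma^1_1$ relation $R_{\max}$ such that for codes $x$ and $y$ of conditions, $R_{\max}(x,y)$ holds iff $y$ codes a strictly stronger condition than $x$.

Call a generic iteration of a condition {\em correct} if it has length $\omega_1+1$ and its last model $(N^*;\in,I^*,a^*)$ satisfies $a^*=A$ and $I^*=\NS\cap N^*$. Then $g_A$ is the set of conditions which have a correct iteration. Write
$${\cal H}=(H_{\omega_2};\in,\NS,A).$$
Under $\MM$, the ideal $\NS$ is saturated, ${\cal H}$ has size $\aleph_2$, and ${\cal H}$ is a condition in $V^{\Col(\omega,\omega_2)}$. Also, $g_A$ is a filter without a strongest element, and $\bar{\cal H}\in g_A$ for every countable $X\prec H_\theta$ with $A\in X$ and $\theta$ large. See \cite[Lemma 2.5 and Claim 2.6]{AS}.

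\begin{theorem}\label{ASforcing} {\em\textbf{(Asper\'o-Schindler)}}
Assume $\MM$. Let $T$ be a tree on $\omega\times\omega_2$. Suppose that in $V^{\Col(\omega,\omega_2)}$, every element of $p[T]$ codes a $\Pmax$ condition, and one of these conditions is stronger than ${\cal H}$. Then some stationary set preserving forcing adds a real in $p[T]$ together with a correct iteration of the condition which it codes.
\end{theorem}

This is what is proved in \cite[Section 3]{AS}. The result is stated there, as Lemma 2.14, for a dense set in a productive pointclass. That hypothesis serves only to produce a tree with the above properties, in Claim 3.1 of that paper.

Let $N\prec H_\theta$ have size $\aleph_1$, with $\omega_1\subset N$. A {\em filtration} of $N$ is a continuous increasing $\omega_1$-chain of countable sets with union $N$. We say that $N$ is {\em internally club} if it has a filtration consisting of elements of $N$. It is {\em guessing} if for all $z\in N$ and $d\subset z$ such that $d\cap u\in N$ for every countable $u\in N$, there is $W\in N$ with $W\cap N=d\cap N$.

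\begin{theorem}\label{guess} {\em\textbf{(Viale-Wei\ss{}, Viale)}}
Let $\theta\geq\omega_2$ be regular.
\begin{enumerate}
\item[(1)] Under $\PFA$, there are stationarily many internally club guessing models $N\prec H_\theta$.
\item[(2)] Under $\MM^{++}$, for every stationary ${\cal S}\subset[H_\theta]^\omega$, there are stationarily many such $N$ for which ${\cal S}\cap[N]^\omega$ is stationary in $[N]^\omega$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 4.4]{Vi}, which builds on \cite{VW} and on work of Krueger. It is proved by exhibiting a proper forcing which collapses $H_\theta$ to $\omega_1$, such that $N'\cap H_\theta$ is as required whenever $N'$ is a suitable model with a generic filter. For (2), take a name $(\dot X_\xi\colon\xi<\omega_1)$ for a filtration of $H_\theta^V$. By properness, $\{\xi\colon\dot X_\xi\in{\cal S}\}$ is forced to be stationary, and $\MM^{++}$ lets us choose the filter so that it interprets this name as a stationary set.

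\begin{theorem}\label{special} {\em\textbf{(Baumgartner \cite[Section 7]{Ba})}}
Assume $\PFA$. For every tree ${\cal T}$ of height and size $\omega_1$ there is $f\colon{\cal T}\to\omega$ such that whenever $s\leq t$, $s\leq t'$, and $f(s)=f(t)=f(t')$, the nodes $t$ and $t'$ are comparable.
\end{theorem}

\begin{definition}
A tree $T$ on $\omega\times{\rm Ord}$, or a pair of such trees, is {\em tame} iff $\R\cap L[T,x]$ is countable for every real $x$.
\end{definition}

If $T$ is tame, $\alpha<\omega_1$, and $a\subset\alpha$, then ${\cal P}(\alpha)\cap L[T,a]$ is countable. Every tree in a determinacy model is tame. Under $\ZF+\DC+\AD_\R$, every set of reals is Suslin, by results of Martin and Woodin, see \cite{La2}. Therefore the first parts of Theorems \ref{main} and \ref{ub} are special cases of the following.

\begin{theorem}\label{general}
\begin{enumerate}
\item[(1)] Assume $\MM^{++}$. Let $T$ be tame, and suppose that the elements of $p[T]$ code the members of a dense set $D\subset\Pmax$. Then $g_A\cap D\neq\emptyset$.
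\item[(2)] Assume $\PFA$. If $(T_0,T_1)$ is tame and $p[T_1]=\R\setminus p[T_0]$, then $p[T_0]$ is universally Baire.
\end{enumerate}
\end{theorem}

Both parts come from one lemma.

\begin{lemma}\label{mainlemma}
Assume $\PFA$. Let $T$ be tame, let $\lambda$ be an uncountable cardinal, let $\tau$ be a $\Col(\omega,\lambda)$-name for a real, and let $R$ be a binary $\Sigma^1_1$ relation. Let $\theta>2^\lambda$ be regular. Suppose that for club many countable $X\prec H_\theta$ and all $h$ which are $\Col(\omega,\bar\lambda)$-generic over $\bar X$, there is $y\in p[T]$ with $R(\bar\tau^h,y)$.

Then there is a tree $T'$ on $\omega\times\lambda$ such that $p[T']\subset p[T]$ holds in $V$ and
$$\Vdash_{\Col(\omega,\lambda)}\ \exists y\in p[T']\ R(\tau,y).$$
\end{lemma}

\pf{} of Theorem \ref{general} from Lemma \ref{mainlemma}.
(1): Let $\lambda=\omega_2$, and let $\tau$ name a code for ${\cal H}$. For club many $X$, each $\bar\tau^h$ codes the condition $\bar{\cal H}$, and $D$ has an element strictly below it. Let $T'$ be given by Lemma \ref{mainlemma} for $R=R_{\max}$.

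In $V$, the set $p[T']$ is disjoint from the projection of every Shoenfield tree for the $\Sigma^1_2$ set of reals which do not code conditions. Disjointness of projections is absolute. Hence $p[T']$ consists of codes for conditions in all generic extensions, and Theorem \ref{ASforcing} applies to $T'$.

Consider the structure ${\cal M}$ with universe $H_{\omega_3}$ and with $T'$ and $A$ among its relations. Let $\varphi({\cal M})$ say that there are a branch $(y,b)$ through $T'$ and a correct iteration of the model coded by $y$. This is $\Sigma_1$, and it can be forced while preserving stationary sets. So there is an elementary $\pi\colon\bar{\cal M}\to{\cal M}$ such that $\varphi(\bar{\cal M})$ holds, say by virtue of $(y,b)$. Then $(y,\pi\circ b)$ is a branch through $T'$, so $y\in p[T]$ and $y$ codes a member of $D$. As $\pi$ fixes all $\xi\leq\omega_1$, the iteration really is correct, and this member of $D$ is in $g_A$.

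(2): Let $T\in L[T_0,T_1]$ project to $\{i^\frown x\colon i<2,\ x\in p[T_i]\}$. Let $R(x,y)$ say that $y$ is $0^\frown x$ or $1^\frown x$. Fix $\lambda$. For each name $\tau$, Lemma \ref{mainlemma} gives trees $T_0^\tau$ and $T_1^\tau$ such that $p[T_i^\tau]\subset p[T_i]$ and $\tau$ is forced to lie in $p[T_0^\tau]\cup p[T_1^\tau]$. Let $U_i$ be the disjoint union of $T_i$ and all the $T_i^\tau$. Then $p[U_i]=p[T_i]$ in $V$. In $V^{\Col(\omega,\lambda)}$, the sets $p[U_0]$ and $p[U_1]$ remain disjoint and cover the reals. As $\lambda$ was arbitrary, $p[T_0]$ is universally Baire.
\done{Theorem \ref{general}}

Let us outline the proof of Lemma \ref{mainlemma}. For a countable hull $X$, the model $L[T,\bar\tau]$ contains a tree on $\omega\times\bar\lambda$ which does for $\bar\tau$ what $T'$ should do for $\tau$. If this tree belongs to $\bar X$ for stationarily many $X$, then pressing down produces $T'$. So we need hulls for which $L[T,\bar\tau]$ has no subset of $\bar\lambda$ outside $\bar X$.

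Follow a filtration of a guessing model, and code it by a set $Y\subset\omega_1$. If the $\xi$-th hull misses a subset, then a specializing function converts that subset into a real which first appears in $L[T,Y\cap\xi]$. If this happened on a club, almost disjoint coding would put uncountably many reals into a single $L[T,r]$. The next section carries this out.

\section{Full hulls.}\label{hulls}

Throughout this section, $T$ is a tame tree and $\PFA$ holds.

\subsection{Stages without new reals.}

For $Y\subset\omega_1$, let
$$S(Y)=\Big\{\xi<\omega_1\colon\ \R\cap L[T,Y\cap\xi]\subset\bigcup_{\eta<\xi}L[T,Y\cap\eta]\Big\}.$$

\begin{lemma}\label{stat}
$S(Y)$ is stationary.
\end{lemma}

\pf. Suppose that the club $C$ is disjoint from $S(Y)$. For $\xi\in C$, let $a_\xi$ be the least subset of $\omega$, in the canonical well-order of $L[T,Y\cap\xi]$, which lies in no $L[T,Y\cap\eta]$ with $\eta<\xi$. The $a_\xi$ are pairwise distinct. Let $z_\xi\subset\omega$ code the pair $(\xi',Y\cap\xi')$, where $\xi'$ is the next element of $C$.

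For $a\subset\omega$ and $n<\omega$, let $d(a,n)$ be the set of G\"odel numbers of the triples $(n,k,a\cap k)$, $k<\omega$. These sets are infinite and pairwise almost disjoint. By $\MA$ there is $r\subset\omega$ such that for all $\xi\in C$ and $n<\omega$,
$$n\in z_\xi\iff r\cap d(a_\xi,n)\mbox{ is infinite.}$$
Let $z$ code $(\min C,Y\cap\min C)$.

Inside $L[T,r,z]$ we now recover $((\xi,Y\cap\xi,a_\xi)\colon\xi\in C)$ by recursion. The pair $(\xi,Y\cap\xi)$ and the tree $T$ determine $a_\xi$ by an absolute definition. From $a_\xi$ and $r$ we read off $z_\xi$, and hence the next pair. At limit stages we take unions. So $L[T,r,z]$ has uncountably many reals, contradicting tameness.
\done{Lemma \ref{stat}}

The following refinement is needed only in Section \ref{top}.

\begin{lemma}\label{ST}
If $\NS$ is saturated, there is a stationary $S_T\subset\omega_1$ such that $S_T\setminus S(Y)$ is nonstationary for every $Y\subset\omega_1$.
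\end{lemma}

\pf. Suppose first that $Y\cap\xi\in L[Y'\cap\xi]$ for club many $\xi$. We check that $S(Y')\setminus S(Y)$ is nonstationary. For $\eta<\omega_1$, choose $\rho(\eta)<\omega_1$ so that every real of $L[T,Y'\cap\eta]$ which lies in some $L[T,Y\cap\zeta]$, $\zeta<\omega_1$, lies in $L[T,Y\cap\rho(\eta)]$. If $\xi\in S(Y')$ is closed under $\rho$ and $Y\cap\xi\in L[Y'\cap\xi]$, then $\xi\in S(Y)$.

If the lemma fails, then the stationary sets which are disjoint from some $S(Y)$ are dense. By saturation, there is a maximal antichain $\{A_i\colon i<\nu\}$, $\nu\leq\omega_1$, with sets $Y_i$ such that $A_i\cap S(Y_i)=\emptyset$. Let $Y'$ code $(Y_i\colon i<\nu)$ by G\"odel pairing. By the first paragraph, every $S(Y')\cap A_i$ is nonstationary. Hence $S(Y')$ is nonstationary, contradicting Lemma \ref{stat}.
\done{Lemma \ref{ST}}

\subsection{Many hulls are full.}

Let $\lambda$ be an uncountable cardinal, let $Z\subset\lambda$, and let $\theta>2^\lambda$ be regular.

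\begin{definition}
A countable $X\prec H_\theta$ with $\lambda,Z\in X$ is {\em full} (for $T$ and $Z$) iff every subset of $\bar\lambda$ in $L[T,\bar Z]$ belongs to $\bar X$.
\end{definition}

There is a bijection between $\bar\lambda$ and $L_{\bar\lambda}$ in $L\cap\bar X$. So if $X$ is full, then $\bar X$ contains every subset of $L_{\bar\lambda}$ in $L[T,\bar Z]$.

For countable $u\subset\lambda$, let $\pi_u$ be the transitive collapse of $u$, and let
$$\Phi(u)=\{w\subset u\colon\pi_u[w]\in L[T,\pi_u[Z\cap u]]\}.$$
Each $\Phi(u)$ is countable, and $\Phi\in H_\theta$.

\begin{lemma}\label{key}
Let $N\prec H_\theta$ be an internally club guessing model with $\lambda,Z,\Phi\in N$, and let $(X_\xi\colon\xi<\omega_1)$ be a filtration of $N$. Then there is $Y\subset\omega_1$ such that $X_\xi$ is full for all but nonstationarily many $\xi\in S(Y)$.
\end{lemma}

\pf. Any two filtrations agree on a club, so we may assume that $X_\xi\in N$ for all $\xi$. Put $u_\xi=X_\xi\cap\lambda$. Then $u_\xi\in N$ and $\Phi(u_\xi)\subset N$. Let
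$${\cal T}=\{(\xi,v)\colon\xi<\omega_1,\ v\subset u_\xi,\ v\in N\},$$
where $(\eta,v')\leq(\xi,v)$ iff $\eta\leq\xi$ and $v'=v\cap u_\eta$. This is a tree of height and size $\omega_1$. Let $f\colon{\cal T}\to\omega$ be as in Theorem \ref{special}. For $s\in{\cal T}$, the set
$$b_s=\{t\in{\cal T}\colon\exists t'\ (s\leq t',\ t\leq t',\ f(t')=f(s))\}$$
is a downward closed chain.

Suppose that $b_s$ is cofinal, and let $d$ be the union of its second coordinates. Every countable $u\in N$ is contained in some $X_\eta$, so $d\cap u\in N$. As $N$ is guessing, we may pick $W_s\subset\lambda$ in $N$ with $W_s\cap N=d$. Thus $W_s\cap u_\eta=v$ for all $(\eta,v)\in b_s$.

Fix a bijection $e\colon\omega_1\to N$. Let $Y\subset\omega_1$ code the following objects by G\"odel pairing:
\begin{itemize}
\item a sequence of surjections $c_\eta\colon\omega\to\eta$, for $0<\eta<\omega_1$;
\item the sets $e^{-1}[\lambda]$, $e^{-1}[Z]$, and $\{(i,j)\colon e(i)\in e(j)\}$;
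\item the set $\{(\eta,i)\colon e(i)\in u_\eta\}$;
\item the set $\{(\eta,j,n)\colon(\eta,e(j))\in{\cal T}\mbox{ and }f(\eta,e(j))=n\}$.
\end{itemize}
Club many limit ordinals $\xi<\omega_1$ have the following properties. For (C.2) and (C.3) we use tameness.
\begin{enumerate}
\item[(C.1)] $\xi$ is closed under pairing, $e[\xi]=X_\xi\prec H_\theta$, $\lambda,Z\in X_\xi$, and $e^{-1}[u_\eta]$ is bounded in $\xi$ for all $\eta<\xi$.
\item[(C.2)] $\omega_1^{L[T,Y\cap\eta]}<\xi$ for all $\eta<\xi$.
\item[(C.3)] If $\eta,\zeta<\xi$, $x\in{\cal P}(\zeta)\cap L[T,Y\cap\eta]$, and $e[x]\in N$, then $e[x]\in X_\xi$.
\item[(C.4)] If $s=(\eta,v)\in{\cal T}$, $\eta<\xi$, and $v\in X_\xi$, then either $b_s$ has height less than $\xi$, or $b_s$ is cofinal and $W_s\in X_\xi$.
\end{enumerate}
Fix such a $\xi$ in $S(Y)$. We show that $X=X_\xi$ is full. Write $K=L[T,Y\cap\xi]$. By (C.1), $K$ contains the restrictions to $\xi$ of the objects coded by $Y$.

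\begin{claim}\label{cl}
Every bounded subset of $\xi$ in $K$ lies in $L[T,Y\cap\eta]$ for some $\eta<\xi$. Moreover, $\xi=\omega_1^K$.
\end{claim}

\pf{} of Claim \ref{cl}. Let $x\in K$ be a subset of some $\zeta$ with $0<\zeta<\xi$. As $\xi\in S(Y)$, the real $c_\zeta^{-1}[x]$ lies in $L[T,Y\cap\eta]$ for all large $\eta<\xi$. So does $c_\zeta$, and hence so does $x$. All ordinals below $\xi$ are countable in $K$. A real of $K$ coding $\xi$ would lie in some $L[T,Y\cap\eta]$ with $\eta<\xi$, contrary to (C.2).
\done{Claim \ref{cl}}

Let $w\in\Phi(u_\xi)$. We need some $W\in X$ with $W\subset\lambda$ and $W\cap X=w$. The map $i\mapsto\pi_{u_\xi}(e(i))$ on $e^{-1}[u_\xi]$ belongs to $K$. Hence $\bar Z\in K$, so $L[T,\bar Z]\subset K$, and therefore $e^{-1}[w]\in K$.

For $\eta<\xi$, put $v_\eta=w\cap u_\eta$. Then $v_\eta\in N$, since $w\in N$. Also, $e^{-1}[v_\eta]$ is a bounded subset of $\xi$ in $K$. By Claim \ref{cl} and (C.3), $v_\eta\in X$. Thus $v_\eta=e(j)$ for some $j<\xi$. Inside $K$, this $j$ is identified as the unique $j<\xi$ for which $(\eta,e(j))\in{\cal T}$ and
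$$\{i<\xi\colon e(i)\in e(j)\}=e^{-1}[w]\cap e^{-1}[u_\eta].$$
It follows that the function $\eta\mapsto f(\eta,v_\eta)$ from $\xi$ to $\omega$ belongs to $K$. As $\xi=\omega_1^K$, it is constant on an unbounded subset of $\xi$.

Let $\eta_0$ be the least element of that subset, and let $s=(\eta_0,v_{\eta_0})$. Then $(\eta,v_\eta)\in b_s$ for all $\eta<\xi$. By (C.4), $b_s$ is cofinal and $W_s\in X$. We have $W_s\cap u_\eta=v_\eta$ for all $\eta<\xi$, and so $W_s\cap X=w$.
\done{Lemma \ref{key}}

\begin{corollary}\label{full}
\begin{enumerate}
\item[(1)] The full $X\prec H_\theta$ form a stationary set.
\item[(2)] Assume $\MM^{++}$. Then there is a club ${\cal C}\subset[H_\theta]^\omega$ such that every $X\in{\cal C}$ with $X\cap\omega_1\in S_T$ is full.
\end{enumerate}
\end{corollary}

\pf. (1): Given a function $F\colon H_\theta^{<\omega}\to H_\theta$, use Theorem \ref{guess} (1) to find $N$ as in Lemma \ref{key} which is closed under $F$. Club many $X_\xi$ are closed under $F$. By Lemmas \ref{stat} and \ref{key}, one of them is full.

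(2): Otherwise the set ${\cal S}$ of non-full $X$ with $X\cap\omega_1\in S_T$ is stationary. Choose $N$ by Theorem \ref{guess} (2), and let $Y$ be given by Lemma \ref{key}. Club many $\xi$ satisfy $X_\xi\cap\omega_1=\xi$. So $X_\xi$ is not full for stationarily many $\xi\in S_T$. By Lemma \ref{ST}, stationarily many of these $\xi$ are in $S(Y)$, a contradiction.
\done{Corollary \ref{full}}

\subsection{Pressing down on trees.}

\begin{lemma}\label{small}
Let $K$ be an inner model of $\ZFC$, let $U\in K$ be a tree on $\omega\times\kappa$, and let $\dot y,\dot b\in K$ be $\Col(\omega,\alpha)$-names, where $\alpha$ is infinite. There is a tree $U'\in K$ on $\omega\times\alpha$ such that $p[U']\subset p[U]$ in every outer model of $K$, and $\dot y^h\in p[U']$ whenever $h$ is $K$-generic and $(\dot y^h,\dot b^h)\in[U]$.
\end{lemma}

\pf. Pick $k\colon\alpha\to\kappa$ in $K$ whose range contains each ordinal below $\kappa$ which some condition forces to be some $\dot b(n)$. Let $U'=\{(s,t)\colon(s,k\circ t)\in U\}$.
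\done{Lemma \ref{small}}

\pf{} of Lemma \ref{mainlemma}. Let $Z\subset\lambda$ code $\tau$ via a bijection between $\lambda$ and $L_\lambda$ in $L$. By Corollary \ref{full} (1), stationarily many $X$ contain $\tau$ and this bijection, are full, and lie in the club of the hypothesis. Fix such an $X$, and let $K=L[T,\bar Z]$. Then $\bar\tau\in K$, and every filter on $\Col(\omega,\bar\lambda)$ which is generic over $\bar X$ is generic over $K$.

Let $h\in V$ be such a filter. There is $y\in p[T]$ with $R(\bar\tau^h,y)$. This says that a certain tree in $K[h]$ is ill-founded, so there are such a $y$ and a branch $(y,b)\in[T]$ in $K[h]$. Every condition lies in some such $h$. Hence there are names $\dot y,\dot b\in K$ for which $K$ satisfies
$$\Vdash(\dot y,\dot b)\in[T]\ \wedge\ R(\bar\tau,\dot y).$$
Apply Lemma \ref{small} to get a tree $U_X\in K$ on $\omega\times\bar\lambda$ with $p[U_X]\subset p[T]$. By fullness, $U_X\in\bar X$. For every $\bar X$-generic $h\in V$ there is $y\in p[U_X]$ with $R(\bar\tau^h,y)$, and by absoluteness there is one in $\bar X[h]$. So $\bar X$ satisfies that the existence of such a $y$ is forced.

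Let $T_X\in X$ be the tree which collapses to $U_X$. By elementarity, $T_X$ is a tree on $\omega\times\lambda$, and $\Col(\omega,\lambda)$ forces that there is $y\in p[T_X]$ with $R(\tau,y)$. By pressing down, there is a single $T'$ such that $T_X=T'$ for stationarily many $X$.

Finally, let $(y,b)\in[T']$ in $V$. Choose one of these $X$ with ${\rm ran}(b)\subset X$. Collapsing $b$ pointwise shows that $y\in p[U_X]\subset p[T]$.
\done{Lemma \ref{mainlemma}}

In Theorem \ref{general} (1), tameness cannot be omitted, as the dense set $\Pmax\setminus g_A$ is the projection of a tree on $\omega\times\omega_2$. Nor is it enough that $D$ lie in a model without an $\omega_1$-sequence of distinct reals.

To see this, assume $\MM^{++}$ and a supercompact cardinal, and take a selective ultrafilter ${\cal U}\in L(\R)[g_A]$. By a theorem of Todorcevic, see \cite{Fa}, ${\cal U}$ is generic over $L(\R)$ for ${\cal P}(\omega)/{\rm fin}$. By \cite{HMW}, $L(\R)[{\cal U}]$ has no new sets of ordinals, hence no $\omega_1$-sequence of distinct reals. If $g_A$ were generic over $L(\R)[{\cal U}]$, some condition would force a name in $L(\R)$ to equal $\check{\cal U}$. This would give ${\cal U}\in L(\R)$, contradicting $\AD$.

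\section{Sets which are not Suslin in the model.}\label{top}

We now prove the second parts of Theorems \ref{main} and \ref{ub}. Throughout this section we assume $\MM^{++}$, and $\Omega$ is a measurable Woodin cardinal. By reflection, $\Omega$ is a limit of Woodin limits of Woodin cardinals.

A tree $U$ on $\omega\times\kappa$ is {\em $\gamma$-weakly homogeneous} if there is a countable set $\sigma$ of $\gamma$-complete measures with the following property. For every $x\in p[U]$ there is a countably complete tower $(\mu_n\colon n<\omega)$ from $\sigma$ such that $\mu_n$ concentrates on $U_{x\res n}=\{t\in\kappa^n\colon(x\res n,t)\in U\}$. Here, countable completeness means that whenever $A_n\in\mu_n$ for all $n$, some $b$ has $b\res n\in A_n$ for all $n$.

We use the following known results. For (W.1) through (W.4), see \cite{La} and \cite{St2}.
\begin{enumerate}
\item[(W.1)] (Woodin) For every tree $U$ there is $\alpha<\Omega$ such that in $V^{\Col(\omega,\alpha)}$, $U$ is $\gamma$-weakly homogeneous for all $\gamma<\Omega$.
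\item[(W.2)] (Levy-Solovay, Martin-Solovay) Forcing of size less than $\gamma$ preserves $\gamma$-weak homogeneity, and each $\gamma$-complete measure of the extension is generated by one of the ground model. If $U$ is $\gamma$-weakly homogeneous for all $\gamma<\Omega$, then $p[U]$ is universally Baire in $V_\Omega$.
\item[(W.3)] (Woodin) Let $\delta$ be a Woodin limit of Woodin cardinals, and let $G$ be generic for the countable stationary tower ${\mathbb Q}_{<\delta}$. The generic embedding $j\colon V\to P$ has $j(\omega_1)=\delta$, and $P$ is transitive and closed under $\omega$-sequences in $V[G]$. For $a\in{\mathbb Q}_{<\delta}$, we have $a\in G$ iff $j[\bigcup a]\in j(a)$. Every element of $P$ is of the form $j(f)(u)$ with ${\rm dom}(f)\in V_\delta$. Every real of $V[G]$ lies in $V[h]$ for some $h\in V[G]$ which is $\Col(\omega,\lambda)$-generic over $V$, where $\lambda<\delta$ is an uncountable cardinal of $V$.
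\item[(W.4)] (Steel, Woodin) If $B$ is universally Baire in $V_\Omega$, then there is $C\subset\R$ such that $L(C,\R)\models\AD^+$, the set $B$ is Suslin and co-Suslin in $L(C,\R)$, and all sets of reals in $L(C,\R)$ are universally Baire in $V_\Omega$.
\item[(W.5)] (Woodin) Under $\AD^+$, either every set of reals is Suslin, or there is a largest Suslin cardinal. In the second case some set is Suslin but not co-Suslin. See \cite{La2}.
\item[(W.6)] (Woodin) If $M_0$ and $M_1$ are divergent models of $\AD^+$ and $\Gamma={\cal P}(\R)\cap M_0\cap M_1$, then $\Gamma={\cal P}(\R)\cap L(\Gamma,\R)$ and $L(\Gamma,\R)\models\AD_\R+\DC$. See \cite[Section 1]{Tr}.
\end{enumerate}

The point of the next theorem is that no tree for the complement is assumed.

\begin{theorem}\label{onesided}
If $T$ is tame, then $p[T]$ is universally Baire in $V_\Omega$.
\end{theorem}

\pf. Let $B=p[T]$. Let $U$ be the disjoint union of all trees $U'$ such that $U'$ is a tree on $\omega\times\lambda$ for some $\lambda<\Omega$ and $p[U']\subset B$. Then $p[U]=B$. Let $\alpha$ be as in (W.1) for $U$, and let $\delta$ be a Woodin limit of Woodin cardinals with $\alpha<\delta<\Omega$. Let $G\subset{\mathbb Q}_{<\delta}$ be generic with $S_T\in G$, and let $j\colon V\to P$ be the generic embedding. Thus $\omega_1^V\in j(S_T)$.

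\begin{claim}\label{incl}
In $V[G]$, $j(B)\subset p[U]$.
\end{claim}

\pf{} of Claim \ref{incl}. Let $x\in j(B)$, so that $x\in p[j(T)]$. By (W.3), $x=\tau^h$ for some $\Col(\omega,\lambda)$-name $\tau\in V$ and some $V$-generic $h\in V[G]$, where $\lambda<\delta$. In $V$, let $Z\subset\lambda$ code $\tau$ as before, let $\theta=(2^\lambda)^+$, and let ${\cal C}$ be the club from Corollary \ref{full} (2).

Then $j[H_\theta^V]\in j({\cal C})$, and the intersection of $j[H_\theta^V]$ with $\omega_1^P$ is $\omega_1^V\in j(S_T)$. So $P$ satisfies that $j[H_\theta^V]$ is full for $j(T)$ and $j(Z)$. The collapse of this hull is $H_\theta^V$. Hence, with $K=L[j(T),Z]$, every subset of $L_\lambda$ in $K$ belongs to $V$.

In particular, $h$ is generic over $K$. We have $x\in K[h]$, and by absoluteness $K[h]$ has a branch $(x,b)$ through $j(T)$. Lemma \ref{small} yields a tree $U'\in K$ on $\omega\times\lambda$ with $x\in p[U']\subset p[j(T)]$. Then $U'\in V$. If $y\in p[U']\cap V$, then $j(y)=y\in j(B)$, so $y\in B$. Thus $U'$ is one of the components of $U$, and $x\in p[U]$.
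\done{Claim \ref{incl}}

Let $\gamma$ be a cardinal with $2^\delta<\gamma<\Omega$. The model $V[G]$ contains a $\Col(\omega,\alpha)$-generic filter over $V$. So by (W.1) and (W.2), $U$ is $\gamma$-weakly homogeneous in $V[G]$, as witnessed by the measures generated by a countable set $\sigma$ of $\gamma$-complete measures of $V$. The set $j[\sigma]$ belongs to $P$ and is countable there. We show that it witnesses in $P$ that $j(U)$ is $j(\gamma)$-weakly homogeneous.

Let $x\in P$ be in $p[j(U)]$, i.e., $x\in j(B)$. By Claim \ref{incl}, there is a tower $(\mu_n\colon n<\omega)$ from $\sigma$ with $U_{x\res n}\in\mu_n$ which is countably complete in $V[G]$. The tower $(j(\mu_n)\colon n<\omega)$ belongs to $P$, and $j(U)_{x\res n}\in j(\mu_n)$.

To see that it is countably complete, let $A_n\in j(\mu_n)$ for $n<\omega$. Write $A_n=j(f_n)(u_n)$ with ${\rm dom}(f_n)\in V_\delta$, and put
$$B_n=\bigcap\{f_n(u)\colon u\in{\rm dom}(f_n)\mbox{ and }f_n(u)\in\mu_n\}.$$
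Then $B_n\in\mu_n$ by $\gamma$-completeness, and $j(B_n)\subset A_n$. Choose $b\in V[G]$ with $b\res n\in B_n$ for all $n$. Then $j\circ b\in P$, and $(j\circ b)\res n\in A_n$ for all $n$.

By elementarity, $U$ is $\gamma$-weakly homogeneous in $V$. As $\gamma$ can be taken arbitrarily large below $\Omega$, we are done by (W.2).
\done{Theorem \ref{onesided}}

\pf{} of Theorems \ref{main} (2) and \ref{ub} (2). Let $M$ be a determinacy model satisfying $\AD^+$. We first show that every set of reals in $M$ is universally Baire in $V_\Omega$. If every set is Suslin in $M$, this follows from Theorem \ref{onesided}.

Otherwise, by (W.5), some $B$ is Suslin but not co-Suslin in $M$. By Theorem \ref{onesided}, $B$ is universally Baire in $V_\Omega$. Let $M'=L(C,\R)$ be given by (W.4) for $B$. It suffices to see that ${\cal P}(\R)\cap M\subset M'$, so suppose that this fails.

If ${\cal P}(\R)\cap M'\subset M$, then a scale on $\R\setminus B$ in $M'$ is coded by a set of reals in $M$. If not, then $M$ and $M'$ diverge. In that case, by (W.6), $\R\setminus B$ has a scale in $L(\Gamma,\R)$, where $\Gamma={\cal P}(\R)\cap M\cap M'$, and this scale is coded by a set in $\Gamma\subset M$. Either way $B$ is co-Suslin in $M$, a contradiction.

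By (W.4) again, every set of reals in $M$ is now Suslin and co-Suslin in some determinacy model. By Theorem \ref{ub} (1), it is universally Baire. By Theorem \ref{main} (1), $g_A$ meets every dense subset of $\Pmax$ in $M$.

Finally, let $M_0$ and $M_1$ be determinacy models satisfying $\AD^+$, and let $B_0\in M_0$ and $B_1\in M_1$ be sets of reals. By (W.4) applied to their join, $B_0$ and $B_1$ lie in a common determinacy model. By Wadge's lemma, one of them is a continuous preimage of the other or of its complement. Hence $B_0\in M_1$ or $B_1\in M_0$, and the two models do not diverge.
\done{Theorems \ref{main} and \ref{ub}}

\section{Honest consistency.}\label{honest}

This section is independent of the previous two, and we work in $\ZFC$. The following definitions are from \cite[Definitions 2.8 and 2.10]{Sch}, in the form given in \cite[Section 2]{SY}.

A function $F\colon\HC\to\HC$ is {\em strongly universally Baire} if it is induced by a function $f\colon\R\to\R$ on codes such that the graph of $f$ is universally Baire and, in every generic extension, the reinterpretation $f^*$ of $f$ is total and again induces a function on $\HC$. Such an $F$ extends to a function $F^*$ on arbitrary sets: one makes the argument countable and applies $f^*$ to a code for it. A transitive model ${\mathfrak A}$ is {\em $F$-closed} if $F^*(X)\in{\mathfrak A}$ and $F^*\res X\in{\mathfrak A}$ for all $X\in{\mathfrak A}$.

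\begin{definition}
Let ${\cal M}$ be a structure, let $\theta=\aleph_1+|{\rm TC}(\{{\cal M}\})|$, and let $\varphi$ be $\Sigma_1$ in the language with $\in$ and $\NS$. Then $\varphi({\cal M})$ is {\em honestly consistent} iff for every strongly universally Baire $F$, the extension $V^{\Col(\omega,2^\theta)}$ contains an $F$-closed transitive model ${\mathfrak A}$ of $\ZFC^-$ such that
$$H_{\theta^+}^V\in{\mathfrak A},\qquad\NS^{\mathfrak A}\cap V=\NS^V,\qquad{\mathfrak A}\models\varphi({\cal M}).$$
$\MM^{*,++}$ says that $\Psi({\cal M},\varphi)$ holds whenever $\varphi({\cal M})$ is honestly consistent.
\end{definition}

For each $F$ we shall define a set $B_F\subset2^{<\omega_1}$. In $V$, membership of $y\res\xi$ in $B_F$ will be constant on a club, for every $y\colon\omega_1\to2$. A version of the liar paradox will show that this fails in a minimal $F$-closed model.

Fix $F$, and fix $f$ inducing it. Let $E$ be the class of tuples $(\alpha,\tau,p,n,m)$ such that $\alpha$ is an infinite ordinal, $\tau$ is a $\Col(\omega,\alpha)$-name for a real, and $p\Vdash f^*(\tau)(n)=m$. This definition can be read in any generic extension, and the resulting class agrees with $E$ on $V$.

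For $s\colon\xi\to2$ with $\omega\leq\xi\leq\omega_1$, let ${\mathfrak A}(s)=L_\gamma[s,E]$, where $\gamma>\xi$ is least such that this model satisfies $\ZFC^-$ in the language with a predicate for $E$. Such a $\gamma$ exists below $|\xi|^+$.

\begin{lemma}\label{models}
The following hold in $V$ and in its generic extensions, for every $y\colon\omega_1\to2$.
\begin{enumerate}
\item[(1)] ${\mathfrak A}(y)$ is $F$-closed.
\item[(2)] For each formula $\psi$ there are club many $\xi<\omega_1$ such that ${\mathfrak A}(y)\models\psi(y)$ iff ${\mathfrak A}(y\res\xi)\models\psi(y\res\xi)$.
\end{enumerate}
\end{lemma}

\pf. (1): Write ${\mathfrak A}={\mathfrak A}(y)$, and let $X\in{\mathfrak A}$. For some $\alpha$ there is a $\Col(\omega,\alpha)$-name $\tau\in{\mathfrak A}$ for a code of $X$. Separation with the predicate $E$ gives a name $\sigma\in{\mathfrak A}$ for $f^*(\tau)$. So $F^*(X)\in{\mathfrak A}[h]$ for every generic $h$. Taking two mutually generic filters, we see that $F^*(X)\in{\mathfrak A}$. It is the unique set which $\sigma$ is forced to code. Hence $F^*\res{\mathfrak A}$ is definable over $({\mathfrak A};\in,E)$, and Replacement gives $F^*\res X\in{\mathfrak A}$.

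(2): Let $U$ be a tree which projects to the graph of $f^*$ after forcing with $\Col(\omega,\omega_1)$. Let $X\prec H_\chi$ be countable, with $\chi$ large and $U,y\in X$. Since $p[\bar U]\subset p[U]$, every generic extension of $\bar X$ by a collapse of an ordinal below $\omega_2^{\bar X}$ computes $f^*$ correctly. It follows that $t\in E$ iff $\bar t\in E$, for all $t\in X\cap H_{\omega_2}$. Therefore the collapse of $X$ sends ${\mathfrak A}(y)$ to ${\mathfrak A}(y\res\xi)$, where $\xi=X\cap\omega_1$. Now use elementarity.
\done{Lemma \ref{models}}

Let $\psi(s)$ be the following formula.
\begin{quote}
Via G\"odel pairing, $s$ codes a well-founded extensional relation on ${\rm dom}(s)$. Its transitive collapse sends $0$ to a set $B$ such that $\{\xi\in{\rm dom}(s)\colon s\res\xi\in B\}$ is nonstationary in ${\rm dom}(s)$.
\end{quote}
Put
$$B_F=\{s\in2^{<\omega_1}\colon{\rm dom}(s)\geq\omega\mbox{ and }{\mathfrak A}(s)\models\psi(s)\}.$$

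\bigskip
\pf{} of Theorem \ref{incon}. Let ${\cal B}$ be the set of all the $B_F$, and let $\kappa$ be the number of universally Baire sets of reals. Let ${\cal M}$ be the structure with universe $M=\HC\cup\{\omega_1\}\cup{\cal B}$ whose relations are ${\cal B}$ and the singletons $\{\xi\}$, $\xi\leq\omega_1$. It has size at most $\kappa$. We may enlarge its universe by ordinals so that it has size exactly $\kappa$. Let $\varphi({\cal M})$ be the following $\Sigma_1$ statement.
\begin{quote}
There are $B\in{\cal B}$ and $y\colon\omega_1\to2$ such that $y\res\xi\in M$ for all $\xi<\omega_1$, and both $\{\xi<\omega_1\colon y\res\xi\in B\}$ and its complement are stationary.
\end{quote}

First, $\Psi({\cal M},\varphi)$ is false. Suppose that $\pi\colon\bar{\cal M}\to{\cal M}$ is elementary and that $B$ and $y$ witness $\varphi(\bar{\cal M})$. Then $\pi(B)=B_F$ for some $F$, and $\pi$ fixes each $y\res\xi$. So $\{\xi\colon y\res\xi\in B_F\}$ is stationary and co-stationary, contradicting Lemma \ref{models} (2).

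It remains to show that $\varphi({\cal M})$ is honestly consistent. Fix $F$, and let $H=H_{\kappa^+}^V$. The forcing $\Col(\omega_1,H)$ has size $2^\kappa$, so every $\Col(\omega,2^\kappa)$-extension of $V$ contains a $V$-generic filter $G$ for it. The model $V[G]$ has the same $\HC$ as $V$ and preserves stationary subsets of $\omega_1$. In particular, it computes the same $B_F$.

In $V[G]$, choose $y\colon\omega_1\to2$ coding an isomorphic copy of $(H;\in)$ in which $0$ corresponds to $B_F$. Let ${\mathfrak A}={\mathfrak A}(y)$, which is $F$-closed by Lemma \ref{models} (1). We have $H\in{\mathfrak A}\subset V[G]$. Hence $\omega_1^{\mathfrak A}=\omega_1^V$ and $\NS^{\mathfrak A}\cap V=\NS^V$. Also, $y\res\xi\in\HC^V\subset M$ for all $\xi<\omega_1$.

Let $S=\{\xi<\omega_1\colon y\res\xi\in B_F\}$. By the choice of $y$,
$${\mathfrak A}\models\psi(y)\iff{\mathfrak A}\models\mbox{``$S$ is nonstationary.''}$$
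Suppose that ${\mathfrak A}\models\psi(y)$. By Lemma \ref{models} (2), $S$ then contains a club of $V[G]$, while it is disjoint from a club in ${\mathfrak A}\subset V[G]$. This is impossible. So ${\mathfrak A}\models\neg\psi(y)$, and $S$ is stationary in ${\mathfrak A}$. By Lemma \ref{models} (2) once more, $\omega_1\setminus S$ contains a club of $V[G]$, and so it too is stationary in ${\mathfrak A}$. Thus $B_F$ and $y$ witness that ${\mathfrak A}\models\varphi({\cal M})$.
\done{Theorem \ref{incon}}

\section{Open questions.}

Does $\MM^{++}$ by itself imply that $g_A$ is generic over every determinacy model satisfying $\AD^+$? By Theorem \ref{main} (1), a counterexample would have a largest Suslin cardinal. Our use of a large cardinal is confined to Section \ref{top}, where it compensates for the fact that Corollary \ref{full} gives fullness only on a stationary set.

Woodin's axiom $(*)^+$ asks that ${\cal P}(\R)$ be contained in a $\Pmax$ extension of a model $L(\Gamma,\R)$ of $\AD^+$. It fails in the known models of $\MM^{++}$, see \cite{Wo2}. We do not settle whether it is compatible with $\MM^{++}$. Given $\MM^{++}$ and a measurable Woodin cardinal, our results show that $g_A$ is generic over every candidate $L(\Gamma,\R)$ and that $\Gamma$ must consist of universally Baire sets.

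By Theorem \ref{incon}, the restriction of $\MM^{*,++}$ to structures of size $2^{\aleph_0}$ implies that there are more than $2^{\aleph_0}$ universally Baire sets. That restriction holds in the model of \cite{SY}. We do not know whether it is compatible with $\MM^{++}$.

\end{document}
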